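\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\fcov}{\textup{f-cov}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

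\begin{document}
\title{Finite descent and the Hasse principle for a dense set of curves of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curve over a number field is expected to have a rational point whenever it has an adelic point surviving all finite descent obstructions. We prove this for an explicit class of genus two curves over $\Q$, consisting of the members of a rational family dominating the moduli space that satisfy conditions at four places. No assumption is made on Mordell--Weil ranks or Tate--Shafarevich groups. We also show that the rational points can be computed on these curves, on all of their positive quadratic twists, and on a Zariski dense set of hyperelliptic curves of each higher genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve of genus at least $2$ over a number field $k$. An adelic point \emph{survives} a torsor over $X$ if it lifts to a twist of that torsor. The points surviving all torsors under finite group schemes, respectively finite abelian group schemes, form sets
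\begin{equation}\tag{$\dagger$}\label{chain}
X(k)\subset X(\A_k)_\bullet^{\fcov}\subset X(\A_k)_\bullet^{\textup{f-ab}}=X(\A_k)_\bullet^{\operatorname{Br}},
\end{equation}
where the bullet indicates passage to connected components at the infinite places \cite{Stoll}. The following conjecture of Stoll extends a question of Scharaschkin and Skorobogatov.

\begin{conj}\label{conj}
The containments in \eqref{chain} are equalities. In particular, if $X(\A_k)^{\fcov}\ne\emptyset$, then $X(k)\neq\emptyset$.
\end{conj}

The analogue over global function fields holds for nonisotrivial curves \cite{CV}, and Creutz, Pajwani and Voloch \cite{CPV} have reduced the isotrivial case to the constant one. Over number fields the main known criterion requires a nonconstant map from $X$ to an abelian variety whose Mordell--Weil and Tate--Shafarevich groups are finite \cite{Stoll}. Much of the interest lies in the last sentence of the conjecture, which would make the existence of rational points decidable. We prove that sentence for a class of genus $2$ curves defined by elementary conditions on the equation.

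We regard quadratic polynomials as binary forms, and write $D(ax^2+2bx+c)=b^2-ac$.

\begin{defn}\label{def:adm}
A triple $(f_1,f_2,f_3)$ of quadratic polynomials over $\Q$ is \emph{admissible} if the following hold for each $i\in\Z/3\Z$.
\begin{enumerate}
\item[(A1)] $D(f_i)>0$, and there is no point of $\PP^1(\R)$ at which both $f_i\le0$ and $f_{i+1}\le 0$.
\item[(A2)] The roots of the polynomial $u\mapsto D(f_i+uf_{i+1})$ are $\alpha_i$ and $(1-\kappa_i^2)\alpha_i$, with $\alpha_i,\kappa_i\in\Q$ and $\kappa_i>0$.
\item[(A3)] There is a prime $p=p_i\equiv7\pmod 8$ with $\kappa_i\equiv1\pmod p$ such that, after a substitution in $\GL_2(\Q_p)$ and multiplication of the three forms by constants with product in $\Q_p^{\times2}$,
\[
(f_i,f_{i+1},f_{i+2})\equiv(x^2-p,\ 1-px^2,\ x^2+p)\pmod{p^2}.
\]
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:HP}
Let $(f_1,f_2,f_3)$ be admissible and let $X/\Q$ be the genus $2$ curve $y^2=f_1f_2f_3$. If $(x_v)\in X(\A_\Q)^{\fcov}$, then one of $x_{p_1},x_{p_2},x_{p_3}$ lies in $X(\Q)$. In particular,
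\[
X(\A_\Q)^{\fcov}\neq\emptyset\iff X(\Q)\neq\emptyset .
\]
\end{thm}

The same method gives an effective form of the Mordell conjecture for a larger class of curves.

\begin{thm}\label{thm:eff}
There is an algorithm which takes an admissible triple and a separable polynomial $h\in\Q[x]$ that is positive on $\R$, and returns all rational points of the curve $X:y^2=f_1f_2f_3h$. More precisely, it computes a finite subscheme of $X$ containing one of $x_{p_1},x_{p_2},x_{p_3}$ for every $(x_v)\in X(\A_\Q)^{\fcov}$.
\end{thm}

Taking $h$ constant covers all positive quadratic twists of the curves in Theorem~\ref{thm:HP}. Admissibility imposes no condition on the moduli of $X$.

\begin{propn}\label{prop:dense}
The curves in Theorem~\ref{thm:HP} are Zariski dense in $\mathcal M_2$, and so are those among them having a rational point. For every $g\ge2$, the curves of genus $g$ in Theorem~\ref{thm:eff} are Zariski dense in the hyperelliptic locus.
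\end{propn}

\begin{rem}
These results fall short of Conjecture~\ref{conj} even for the curves considered. We use nonabelian torsors, so we obtain nothing about the Brauer set, and we identify only one component of an adelic point. Moreover, (A2) makes the admissible triples a thin set.
\end{rem}

\begin{rem}
A proof of the $p$-adic section conjecture has been announced in \cite{OAI}. Granting it, Theorem~\ref{thm:HP}, the real section conjecture and \cite[Theorem 2.1]{HS} show that a curve as in Theorem~\ref{thm:HP} has a rational point if and only if $\pi_1(X)\to G_\Q$ has a section. We make no other use of \cite{OAI}.
\end{rem}

Helm and Voloch \cite{HV} studied finite descent on modular curves by attaching a compatible system of Galois representations to an adelic point and applying modularity. This was extended, in part conditionally, to Siegel and Hilbert modular varieties in \cite{PVZ,BG}. For general curves, Betts and Stix \cite{BS} prove finiteness of certain local projections of the descent set. Alp\"oge \cite{Alp} proved effective Mordell for curves mapping to a Hilbert modular variety over a totally real field of odd degree, with examples coming from a hypergeometric family. He observed that the \'etale correspondences of Bogomolov and Tschinkel \cite{BT} would then reach all hyperelliptic curves, were it not for the restriction on the field. For arbitrary curves, an algorithm is known under the Hodge, Tate and Fontaine--Mazur conjectures \cite{AL}.

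We build on these ideas, and there are two difficulties to overcome. The first is that lifting a point through an \'etale correspondence usually leads out of the totally real numbers. In Section~\ref{sec:cover} we use (A1) and (A2) to construct a correspondence for which this does not happen. Its target carries the family of abelian varieties of $\GL_2$-type described in Section~\ref{sec:family}. The second difficulty is that the abelian variety supplied by modularity need not be a member of the family. Condition (A3) produces places where the local Galois representation is irreducible, and in Section~\ref{sec:descent} we show that at such a place the global abelian variety is isogenous to the fibre over the given local point.

\section{A totally real \'etale cover}\label{sec:cover}

Fix an admissible triple, put $f=f_1f_2f_3$ and $D_j=D(f_j)$, and let $X$ be as in Theorem~\ref{thm:eff}. The image of $X(\R)$ in $\PP^1(\R)$ consists of three closed arcs $I_i$, where $I_i$ joins a root of $f_i$ to a root of $f_{i+1}$. We construct one cover for each arc. By symmetry it suffices to treat $I=I_1$. Write
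\[
p=p_1,\qquad \kappa=\kappa_1,\qquad u_+=\alpha_1,\qquad u_-=(1-\kappa^2)\alpha_1 .
\]
Since $u_+u_-=D_1/D_2>0$, we have $0<\kappa<1$.

\subsection{The construction}
Choose a square root $\epsilon$ of $(1-\kappa)/(1+\kappa)$ and a root $\beta$ of $f_3$. Put $t=1/(x-\beta)$, and for $j=1,2$ put $a_j=f_j(\beta)$ and $b_j=f_j'(\beta)/(2a_j)$. Then
\begin{equation}\label{eq:t}
t^2f_j(x)/a_j=(t+b_j)^2-D_j/a_j^2 .
\end{equation}
For either choice of $\beta$, (A1) shows that $a_j>0$ and that the sets $\{f_j\le0\}$ are disjoint bounded intervals of the $t$-line, with midpoints $-b_j$ and with $I$ between them. In particular $b_1\neq b_2$. Let
\[
\theta(s)=\frac{4s(1-s^2)}{1-6s^2+s^4},\qquad\text{so that}\qquad\theta(\tan\varphi)=\tan4\varphi .
\]
This map is branched only over $\pm\sqrt{-1}$, has simple zeros at $0,\pm1,\infty$, and is invariant under $s\mapsto(1+s)/(1-s)$. Define algebraic functions $z_1,z_2,u,q,r,s$ of $x$ successively by
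\begin{equation}\label{eq:tower}
\begin{gathered}
z_j+\frac{D_j}{z_j}=2a_j(t+b_j),\qquad u=-\frac{z_1}{z_2},\qquad q^2=1-\frac{u_-}{u},\\
r^2=\frac{\kappa+q}{1+\kappa},\qquad \theta(s)=\frac{\epsilon(r-1)}{r+\epsilon^2}.
\end{gathered}
\end{equation}
Let $\Phi$ be the finite set of all $s$ obtained as $\beta$, $\epsilon$ and the solutions of \eqref{eq:tower} vary. Let $N_0$ be the field generated over $\Qbar(x)$ by all the $z_j,q,r$. Let $N$ be generated over $N_0$ by $\Qbar(X)$ and by $s$ and $\sqrt[4]{s^3-s}$ for all $s\in\Phi$. Both fields are Galois over $\Q(x)$, and $\Gal(N/\Q(x))$ permutes $\Phi$.

Writing $\tilde f_j$ for the polar form of $f_j$, we obtain from \eqref{eq:t} that
\begin{equation}\label{eq:z}
z_j=\frac{\tilde f_j(x,\beta)\pm\sqrt{f_j(x)f_j(\beta)}}{x-\beta}.
\end{equation}
So $z_1,z_2$ generate the function field $\Qbar(x,\sqrt{f_1},\sqrt{f_2})$ of a curve $Z$ of genus $1$. They satisfy
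\begin{equation}\label{eq:rel}
\frac{z_1+D_1/z_1}{a_1}-\frac{z_2+D_2/z_2}{a_2}=2(b_1-b_2).
\end{equation}
Substituting $z_1=-uz_2$ gives
\begin{equation}\label{eq:quad}
\Big(\frac u{a_1}+\frac1{a_2}\Big)z_2^2+2(b_1-b_2)z_2+\frac{D_1}{a_1u}+\frac{D_2}{a_2}=0,
\end{equation}
whose discriminant is $-4D(f_1+uf_2)/(a_1a_2u)$. Hence $u:Z\to\PP^1$ has degree $2$ and is branched over $0,\infty,u_+,u_-$. Its zero $P_0$ is the point $(z_1,z_2)=(0,\infty)$ and its pole is $(\infty,0)$. Both lie over $x=\beta$, where $Z$ is unramified and $X$ is ramified. Using a genus $1$ curve to double a ramification index in this way is an idea from \cite{BT}.

\begin{lemma}\label{lem:etale}
The extension $N/\Qbar(X)$ is unramified.
\end{lemma}

\begin{proof}
The divisors of $f_1$ and $f_2$ on $X$ are even, so adjoining $z_1,z_2$ gives an \'etale cover. We claim that, on the successive covers, the ramification indices of our functions satisfy the following divisibilities.
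\[
\begin{array}{c|c|c}
\text{function}&\text{divisible by $2$ over}&\text{divisible by $4$ over}\\ \hline
u&u_+,\ u_-&0,\ \infty\\
q&\pm\kappa,\ \infty&\pm1\\
r&&\pm1,\ \pm\epsilon\sqrt{-1}\\
\epsilon(r-1)/(r+\epsilon^2)&&0,\ \pm\sqrt{-1}\\
s&&0,\ \pm1,\ \infty
\end{array}
\]
The first row follows from the preceding discussion. Each row shows that the next equation in \eqref{eq:tower} defines an \'etale cover, and that equation then gives the next row. By the last row, the divisor of $s^3-s$ is divisible by $4$.
\end{proof}

The next lemma will allow us to recover the coordinate $y$ on $X$, and not only $x$.

\begin{lemma}\label{lem:sqrt}
The polynomial $f$ is a square in $N_0$.
\end{lemma}

\begin{proof}
Since $f_1$ and $f_2$ are squares, we must treat $f_3$. Adjoining $q$ gives a connected \'etale double cover $Z'\to Z$. The function $\kappa+q$ is a square in $N_0$. On $Z'$ it has odd order exactly at the two points over $P_0$.

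The involution $z_2\mapsto D_2/z_2$ of $Z$ has the $z_1$-line as quotient, so it acts by $-1$ on the Jacobian. It therefore lifts to an involution of $Z'$ whose quotient $Q$ has genus $0$. This $Q$ is a double cover of the $z_1$-line. Let $z_0$ be one of its branch points; it lies over a root $e$ of $f_2$.

The norm of $\kappa+q$ from $Z'$ to $Q$ is a square in $N_0$. As $P_0$ is not fixed by the involution, this norm has odd order exactly at the two points of $Q$ over $z_1=0$. The same is true of $1-z_0/z_1$. Since $Q$ has genus $0$, it follows that $1-z_0/z_1$ is a square in $N_0$, and hence so is its conjugate $1-z_0z_1/D_1$. Their product is linear in $z_1+D_1/z_1$, and so is a constant multiple of $(x-e)/(x-\beta)$.

In the same way $(x-e')/(x-\beta')$ is a square, where $\beta'$ is the other root of $f_3$ and $e'$ is some root of $f_2$. Finally, $(x-e)(x-e')$ is a square in $N_0$ whether or not $e=e'$.
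\end{proof}

\subsection{Real and $p$-adic fibres}

\begin{lemma}\label{lem:real}
If $x$ is in the interior of $I$, then every solution of \eqref{eq:tower} has $s\in\PP^1(\R)$.
\end{lemma}

\begin{proof}
By \eqref{eq:z}, $z_j$ is real. It has the sign of $t+b_j$, and $t$ lies between $-b_1$ and $-b_2$, so $u>0$. As \eqref{eq:quad} has a real root, $D(f_1+uf_2)\le0$. Thus $u$ lies between $u_-$ and $u_+$, which gives $0\le q^2\le\kappa^2$. Hence $q$ and $r$ are real, and all preimages under $\theta$ of a real point are real.
\end{proof}

Let $K$ be a finite extension of some $\Q_p$, with normalised valuation $\ord_K$. If $p\equiv7\pmod8$ and $K$ has residue field $\F_p$, we put
\[
\Omega(K)=\{s\in K:\ \ord_K\theta(s)\in\{1,2,3,5\}\},
\]
and otherwise we put $\Omega(K)=\emptyset$. This is a compact open subset of $K$ which avoids $0,\pm1$ and $\pm\sqrt{-1}$. If $s\in\Omega(K)$, then $s\in\Omega(\Q_p(s))$.

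\begin{lemma}\label{lem:padic}
Let $p=p_1$, use the coordinate provided by \textup{(A3)}, and let $x\in\Q_p$.
\begin{enumerate}
\item Some solution of \eqref{eq:tower} has $s\in\Omega(\Q_p(s))$.
\item If $f(x)$ is a square in $\Q_p$, then every solution has $s\in\Omega(\Q_p(s))$ and $q,r\notin\{0,\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:z}, the values of $u_-/u$ are unchanged by substitutions and by scaling the forms. So we may assume the congruences in (A3). Let $K=\Q_p(\beta)=\Q_p(\sqrt{-p})$ and $\ord=\ord_K$, and note that $\sqrt2\in\Q_p$. The roots of $D(f_1+uf_2)$ are $p(1+O(p))$ and $p^{-1}(1+O(p))$. As $\kappa\equiv1$, the first is $u_-$. Since $\epsilon^2=u_-/(u_+(1+\kappa)^2)$, we find
\[
\ord u_-=2,\qquad\ord(1-\kappa)=4,\qquad\epsilon\in\Q_p,\qquad\ord\epsilon=2 .
\]
Up to squares in $\Q_p$, each of $f_1(x),f_2(x)$ is $1$ or $-p$. Also $f_1(\beta)=-2p(1+O(p))$ and $f_2(\beta)=1+O(p)$. All four are squares in $K$, so the four values of $u$ lie in $K$. Put $H=\ord(u_-/u)$.

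The values of $u$ come in pairs with product $D_1/D_2=u_+u_-$, so one of them has $H\ge2$. For this value we may choose $q\equiv1$ and $r\equiv-1$ in $K$, and then $\ord\theta(s)=2$. By Hensel's lemma, whenever $\theta(s)$ has positive valuation all four possible $s$ lie in $\Q_p(\theta(s))$. This proves (1).

If $|x|<1$, then $f(x)\in-\Q_p^{\times2}$, and if $|x|>1$, then $f(x)$ has odd valuation. So in (2), $x$ is a unit. Then \eqref{eq:z} gives $z_1=(1\pm\sqrt2)\beta+O(p)$, so $\ord z_1=1$. The two values of $z_2$ have unit sum and product $D_2$, so $\ord z_2\in\{0,2\}$. Hence $H\in\{1,3\}$, and $q\in K$ with $q\equiv\pm1$.

If $q\equiv1$, then $\ord(r^2-1)=\ord(q-1)=H$. Thus $r\in K$, and $\ord\theta(s)$ is $2$ or $2+H$. If $q\equiv-1$, then $\ord(\kappa+q)=\ord(1+q)=H$, which is odd. Thus $K(r)/K$ is a ramified quadratic extension, and $\ord_{K(r)}\theta(s)=4-H$.
\end{proof}

\subsection{Density of the admissible triples}

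\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $\mathcal P$ be the variety of tuples $(f_i,\alpha_i,\kappa_i)_{i\in\Z/3\Z}$ in which the $f_i$ are linearly independent, $D(f_i)\kappa_i\neq0$, and
\[
D(f_i+uf_{i+1})=D(f_{i+1})(u-\alpha_i)\big(u-(1-\kappa_i^2)\alpha_i\big).
\]
It maps to the hypersurface $\mathcal V:\prod_i(1-\kappa_i^2)\alpha_i^2=1$. In the coordinates $t_i=(1-\kappa_i)/(1+\kappa_i)$ and $c_i=(1+\kappa_i)\alpha_i$ this reads $\prod t_ic_i^2=1$, so $\mathcal V$ is rational.

A point of $\mathcal V$ prescribes the Gram matrix of $D$ in the basis $(f_i)$ up to a scalar. Over the open set where this matrix is invertible, $\mathcal P$ is therefore a torsor under the similitude group $\mathbb G_m\times\PGL_2$ of $D$. The prescribed form has the isotropic vector $(1,\alpha_1,0)$, and all nondegenerate isotropic ternary forms are similar. So the torsor is generically trivial. Hence $\mathcal P$ is smooth and $\Q$-rational, and satisfies weak approximation.

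A real triple satisfying (A1), with the $f_i$ independent, lifts to a point of $\mathcal P(\R)$ with all $\kappa_i>0$, because each polynomial in (A2) then has two distinct positive roots. For $p\equiv7\pmod8$, consider the triple $(x^2-p,\,1-px^2,\,x^2+p^2x+p)$. The roots of the three polynomials in (A2) lie in $\Q_p$. Their ratios are $p^2$, an element of $p^2\Z_p^\times$, and $-1$. Since $2$ is a square, this triple lifts to a point of $\mathcal P(\Q_p)$ with $\kappa_1\equiv1$.

Now use three different such primes for the three cyclic permutations. By weak approximation the admissible points are Zariski dense in $\mathcal P$, and $\mathcal P$ dominates the space of triples. The positive polynomials $h$ are Zariski dense among those of any given even degree. This gives density in $\mathcal M_2$ and in the hyperelliptic loci.

Finally, given an admissible triple, choose $x_0\in\Q$ with $f(x_0)>0$ which is a unit in each of the three coordinates of (A3). Then $f(x_0)$ is a square in each $\Q_{p_i}$. So $(f(x_0)f_1,f_2,f_3)$ is admissible, and its curve has a rational point.
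\end{proof}

\section{A family of abelian varieties of $\GL_2$-type}\label{sec:family}

Let $\zeta$ be a primitive eighth root of unity, $E=\Q(\zeta)$, $F=\Q(\sqrt2)$ and $U=\PP^1_F\setminus\{0,\pm1,\infty\}$. For a number field $M$, an abelian scheme is \emph{of type $M$} if it has relative dimension $[M:\Q]$ and carries an action of $\OO_M$. An \'etale path between two geometric points of the base induces an isomorphism between the Tate modules of the fibres, which we call \emph{transport}.

\begin{propn}\label{prop:B}
There are a number field $M$ and an abelian scheme $\cB\to U$ of type $M$ with the following properties.
\begin{enumerate}
\item The geometric monodromy is infinite, and the local monodromy at each of $0,\pm1,\infty$ has fourth power $-1$.
\item If $K\supset F$ is a $p$-adic field and $s\in\Omega(K)$, then $V_\lambda\cB_s$ is an absolutely irreducible representation of $G_K$ for every prime $\lambda\nmid p$ of $M$.
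\item Let $s_1,s_2\in U(\Qbar)$ and let $\tau$ be transport along a path from $s_1$ to $s_2$ in $U_{\Qbar}$. If there is a quasi-isogeny $g:\cB_{s_1}\to\cB_{s_2}$ with $V_\ell g\in(M\otimes\Q_\ell)^\times\tau$ for all $\ell$, then $s_1^2=s_2^2$.
\end{enumerate}
\end{propn}

We will use the following standard consequence of Faltings' theorems twice.

\begin{lemma}\label{lem:simple}
Let $k$ be a finitely generated field that embeds in $\R$. Suppose an irreducible two-dimensional $\Qbar_\ell$-representation of $G_k$ occurs in the Tate module of an abelian variety over $k$. Then it occurs in that of a simple isogeny factor $B_0$ of type $M_0$, for some $M_0$. The components of $V_\ell B_0\otimes\Qbar_\ell$ for the embeddings of $M_0$ are irreducible and pairwise nonisomorphic.
\end{lemma}

\begin{proof}
Take a simple factor $B_0$ in which the representation occurs. Let the division algebra $\End^0B_0$ have dimension $n^2$ over its centre $M_0$. By \cite{Fal,FW}, $V_\ell B_0\otimes\Qbar_\ell$ is the sum of $n$ copies each of $[M_0:\Q]$ distinct irreducible representations of equal dimension. Thus $\dim B_0=n[M_0:\Q]$. But $\End^0B_0$ acts on the subspace of $H_1(B_0(\C),\Q)$ fixed by complex conjugation, which has dimension $\dim B_0$. So $n=1$. After an isogeny, $\OO_{M_0}$ acts.
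\end{proof}

\subsection{Construction of the family}
Let $J\to U$ be the Jacobian of the family of genus $5$ curves
\[
C_s:\quad \eta^8=(s^3-s)^3\,\xi^6(\xi-1)(\xi-z)^4,\qquad z=1-s^2 .
\]
The exponents of this cyclic cover at $\xi=0,1,z,\infty$ are $6,1,4,5$ modulo $8$. Under the action of $\mu_8$, $J$ is isogenous to $P\times J'$. Here $\zeta^4=-1$ on the fourfold $P$, and $J'$ is an elliptic curve on which $\zeta^2=-1$, so that $J'$ is isotrivial.

Let $W_j$, for $j=1,3,5,7$, be the eigenspaces of $\mu_8$ on $V_\ell P\otimes\Qbar_\ell$. They are two-dimensional representations of $\pi_1(U_E)$. For every odd $j$, the least positive residues of $6j,j,4j,5j$ modulo $8$ have sum $16$. (This is one of the exponent systems arising from algebraic cycles on Fermat surfaces \cite{AS}.) By the Chevalley--Weil formula, each $W_j$ has Hodge numbers $(1,1)$.

Without the factor $(s^3-s)^3$, the eigenspaces are the irreducible hypergeometric local systems on the $z$-line given by Euler's integral \cite{DM}. Their exponents modulo $\Z$ at $z=0,1,\infty$ are
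\[
\{0,-10j/8\},\qquad\{0,-5j/8\},\qquad\{4j/8,11j/8\}.
\]
The projective local monodromies thus have orders $4,8,8$. They generate an irreducible group which lies neither in the normaliser of a torus nor in $S_4$ or $A_5$, and which is therefore Zariski dense in $\PGL_2$. This persists on the $s$-line. After substituting $z=1-s^2$ and multiplying by $(s^3-s)^{-3j/8}$, the exponents become $\pm3j/8$ at $s=0,\pm1$ and $\pm j/8$ at $\infty$. So the geometric monodromy of $W_j$ lies in $\operatorname{SL}_2$, and each local monodromy has fourth power $-1$.

\begin{proof}[Construction of $\cB$ and proof of Proposition~\ref{prop:B}(1)]
Fix a prime $\ell$. The nontrivial element of $\Gal(E/F)$ exchanges $W_1$ and $W_7$, and geometrically $W_7\cong W_1^\vee\cong W_1$. By Schur's lemma the projectivisation of $W_1$ extends to $\pi_1(U)$. Use a rational point to write $\pi_1(U)=\pi_1(U_{\Qbar})\rtimes G_F$. By a theorem of Tate (see \cite{Pat}), the resulting projective representation of $G_F$ has a continuous linear lift. Together with the geometric action on $W_1$, this defines a representation $W$ of $\pi_1(U)$.

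A continuous character of $G_F$ is a square up to a character of finite order. So, after a twist, $\det W$ is the cyclotomic character times a character of finite order. The same holds for $\det W_1$, since it is a character of $G_E$ with the Hodge--Tate weights of the cyclotomic character. On $\pi_1(U_E)$ the representations $W$ and $W_1$ differ by a character of $G_E$, and this character must now have finite order. Hence they agree over a number field $E'$, and $W$ occurs in the Tate module of $\operatorname{Res}_{E'/F}J_{E'}$.

Apply Lemma~\ref{lem:simple} over $F(s)$. The resulting abelian variety, of type $M$ say, extends to an abelian scheme $\cB$ over $U$. Its homology is an absolutely irreducible local system of $M$-vector spaces, as $W$ is one of its components. Over $\Qbar$ it is an isogeny factor of a power of $J$. So, for every $\ell$, each component of $V_\ell\cB\otimes\Qbar_\ell$ is geometrically isomorphic to some $W_j$. This proves (1).
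\end{proof}

\subsection{The local representations}

\begin{proof}[Proof of Proposition~\ref{prop:B}(2)]
Let $\Theta:\pi_1(U_K)\to\PGL_2(\Qbar_\ell)$ be the projectivisation of a component of $V_\ell\cB\otimes\Qbar_\ell$, with $\ell\neq p$. Its geometric image has trivial centraliser. Hence it agrees on all of $\pi_1(U_{K(\zeta)})$ with the projectivisation of some $W_j$. The curves $C_s$ form a smooth projective family over $\mathcal U=\PP^1_{\OO_K}\setminus\{0,\pm1,\infty\}$, and $K(\zeta)/K$ is unramified. So $\Theta$ factors through $\pi_1(\mathcal U)$.

The function $\theta$ is a local parameter along each removed section. Thus the point $s$ factors through a map $\operatorname{Spec}\OO_K[[\theta]][1/\theta]\to\mathcal U$, with $\theta$ sent to an element of valuation $n$, where $4\nmid n$. By Abhyankar's lemma, the fundamental group of this scheme is an extension of $G_{\F_p}$ by the tame inertia group along $\theta=0$. Let $\delta$ generate the latter; by the computation of the exponents, $\Theta(\delta)$ has order $4$. The image of $G_K$ contains $\delta^n$ and a Frobenius element $\phi$ with $\phi\delta\phi^{-1}=\delta^p$.

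Now $\Theta(\delta)^n\neq1$ fixes exactly two lines. Since $p\equiv-1\pmod4$, the element $\Theta(\phi)$ inverts $\Theta(\delta)$ and so exchanges these lines. Therefore $G_K$ fixes no line.
\end{proof}

\subsection{A Torelli property}

\begin{proof}[Proof of Proposition~\ref{prop:B}(3)]
We work over $U_{\Qbar}$, and write $\A_f$ for the finite adeles of $\Q$. By hypothesis $g=a\tau$ on adelic Tate modules. Here $a\in(M\otimes\A_f)^\times$, because $g$ and $\tau$ both identify the integral Tate modules for almost all $\ell$.

The homology of $P$ is an absolutely irreducible local system over $E$. Hence $E$ is its own centraliser in $\End^0P$. Since there is a nonzero homomorphism $\cB\to P$, it also follows that $P$ is an isogeny factor of a power of $\cB$.

Let $\mathcal H\subset\Hom^0(P_{s_1},P_{s_2})$ be spanned by the maps $\psi'g\psi$, where $\psi:P\to\cB$ and $\psi':\cB\to P$ are homomorphisms of abelian schemes. Transport commutes with $\psi$ and $\psi'$, and $a$ is invertible, so $\mathcal H\otimes\A_f=(\End^0P\otimes\A_f)\tau$. Taking $E$-linear elements, we obtain a quasi-isogeny $g':P_{s_1}\to P_{s_2}$ with $g'=b\tau$ for a finite idele $b$ of $E$.

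As $E$ has class number one, we may assume that $b$ is a unit everywhere. Transport preserves the Weil pairing, so $g'^\dagger g'=b\bar b$, where $\dagger$ is the adjoint for the polarisations. Thus $b\bar b$ is a totally positive unit of $\Z[\sqrt2]$. Such a unit is a square, so we may further assume $b\bar b=1$.

The group ring of $\mu_8$ acts on $J$ through
\[
R=\Z[T]/\big((T^4+1)(T^2+1)\big)=\Z[\zeta]\times_{\F_2[T]/(T^2+1)}\Z[\sqrt{-1}].
\]
The only units of $\F_2[T]/(T^2+1)$ are $1$ and $T$. So $(b,c)$ is a unit of $R\otimes\widehat\Z$ for some $c\in\{1,\sqrt{-1}\}$. On the isotrivial factor $J'$, transport is induced by an isomorphism of fibres. It follows that $(b,c)\tau$ is induced by a quasi-isogeny $J_{s_1}\to J_{s_2}$. This preserves the integral Tate modules and the Weil pairing, and commutes with $\mu_8$. By Torelli's theorem there is a $\mu_8$-equivariant isomorphism $C_{s_1}\cong C_{s_2}$. The exponents $6,1,4,5$ are distinct, so the induced map of $\xi$-lines fixes $0,1,\infty$ and sends $1-s_1^2$ to $1-s_2^2$.
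\end{proof}

\section{Descent sets}\label{sec:descent}

By \cite[Theorem 2.1]{HS}, an adelic point $(y_v)$ of a curve $Y$ over a number field $L$ lies in $Y(\A_L)^{\fcov}$ if and only if there is a section $\sigma:G_L\to\pi_1(Y)$ whose restriction to each $G_{L_v}$ is, up to geometric conjugacy, the section of $y_v$.

Until Section~\ref{sec:proofs}, let $L\subset\Qbar$ be a totally real number field containing $F$, and let $Y/L$ be a smooth projective geometrically connected curve. Let $s\in L(Y)$ be a nonconstant function such that $s^3-s$ is a fourth power in $\Qbar(Y)$.

\begin{thm}\label{thm:key}
Let $(y_v)\in Y(\A_L)^{\fcov}$. Call an embedding $\iota:\Qbar\to\Qbar_p$ \emph{good} if the place $w$ it induces on $L$ satisfies $s(y_w)\in\Omega(L_w)$.
\begin{enumerate}
\item If $\iota$ is good, then $y_w=\iota(y_\iota)$ for a point $y_\iota\in Y(\Qbar)$.
\item The number $s(y_\iota)^2$ is the same for all good $\iota$, and it lies in $L$.
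\item Its height is bounded by a constant computable from $L,Y,s$ and $w$.
\end{enumerate}
\end{thm}

By Hilbert's Theorem 90 there is $m\in L(Y)$ with $4\operatorname{div}m=\operatorname{div}(s^3-s)$. At a point over $\{0,\pm1,\infty\}$, the ramification index of $s$ is $4e$ for some $e$, the local monodromy of $s^*\cB$ is $(-1)^e$, and $m$ has order $e$ or $-3e$. So the quadratic twist of $s^*\cB$ by $m$ extends to an abelian scheme $\cA\to Y$ of type $M$. Let $S$ be a finite set of places, containing the infinite ones, outside which $Y$ has a smooth projective model and $\cA$ extends over it. Then $\cA_y$ has good reduction for all $v\notin S$ and $y\in Y(L_v)$.

We prove the theorem after two lemmas.

\subsection{Modularity}

\begin{lemma}\label{lem:global}
Let $\rho:G_L\to\GL_2(\OO_M\otimes\widehat\Z)$ be continuous. Suppose that for every place $v$ there is $y_v\in Y(L_v)$ such that $\rho|_{G_{L_v}}$ is the Tate module of $\cA_{y_v}$, and that $s(y_w)\in\Omega(L_w)$ for some $w$. Then there is an abelian variety $B/L$ of type $M$ with $V_\lambda B\cong\rho_\lambda$ for all primes $\lambda$ of $M$.
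\end{lemma}

\begin{proof}
At a real place $v$, complex conjugation on $H_1(\cA_{y_v}(\C),\Q)$ commutes with $M$. After extending scalars to $\C$, it exchanges the two Hodge types in each eigenspace of $M$. Hence each $\rho_\lambda$ is totally odd, and every embedding of $M$ occurs once in the Lie algebra of each fibre of $\cA$.

For $v\notin S$, the characteristic polynomial of Frobenius on $V_\lambda\cA_{y_v}$ has coefficients in $M$ and is independent of $\lambda$ prime to $v$ \cite[Chapter II]{Rib}. When $v$ and $\lambda$ have the same residue characteristic, this representation is de Rham with Hodge--Tate weights $\{0,1\}$ at every embedding, and it is crystalline if $v\notin S$. Let $p$ be the prime below $w$. By Proposition~\ref{prop:B}(2), $\rho_\lambda|_{G_{L_w}}$ is absolutely irreducible for $\lambda\nmid p$.

The semisimplifications of the $\rho_\lambda$ thus form a totally odd, regular, irreducible, weakly compatible system, polarised by its determinant. By \cite[Theorem 5.4.1]{BLGGT}, such a system becomes automorphic over a totally real Galois extension $L'/L$. Let $L''$ be the decomposition field of a place of $L'$ over $w$. Then $L'/L''$ is soluble, and $L''$ has a place $w''$ with completion $L_w$.

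Fix $\lambda\nmid p$. By soluble descent \cite[Lemma 2.2.2]{BLGGT}, $\rho_\lambda|_{G_{L''}}$ comes from a Hilbert newform of parallel weight $2$. By local-global compatibility \cite[Theorem 2.1.1]{BLGGT}, this form is supercuspidal at $w''$. Whatever the parity of $[L'':\Q]$, it therefore transfers to a quaternion algebra split at exactly one real place. By \cite{Car}, $\rho_\lambda|_{G_{L''}}$ occurs in the Tate module of the Jacobian of a Shimura curve. So $\rho_\lambda$ occurs in that of its Weil restriction to $L$.

Take $B_0$ and $M_0$ as in Lemma~\ref{lem:simple}. The Frobenius traces of $B_0$ generate $M_0$, since the components of its Tate module are distinct. Hence there is an embedding $M_0\to M$ carrying them to the traces of $\rho$. Put $B=B_0\otimes_{\OO_{M_0}}\OO_M$. For every $\lambda$, the representation $V_\lambda B$ is absolutely irreducible by \cite{Fal}, and it has the same Frobenius traces as $\rho_\lambda$. So the two are isomorphic.
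\end{proof}

\subsection{Rigidity at an irreducible place}

Abelian varieties over a $p$-adic field with isomorphic Tate modules need not be isogenous. They are isogenous when the representations are irreducible.

\begin{lemma}\label{lem:local}
Let $A,B$ be abelian varieties of type $M$ over a finite extension $K$ of $\Q_p$. Let $\psi_\ell:V_\ell B\to V_\ell A$ be $M$-linear isomorphisms of $G_K$-modules, for all primes $\ell$. Suppose $V_\lambda A$ is absolutely irreducible for all $\lambda\nmid p$. Then there is an isogeny $g:B_{\overline K}\to A_{\overline K}$ with $V_\ell g\in(M\otimes\Q_\ell)^\times\psi_\ell$ for all $\ell$.
\end{lemma}

\begin{proof}
By irreducibility the monodromy operator vanishes. So $A$ and $B$ acquire good reduction over a finite Galois extension $K'/K$. Let $\bar A,\bar B$ be the special fibres. The group $\Gamma=\Gal(K'/K)$ acts semilinearly on both, and we put $\mathcal H=\Hom^0_M(\bar B,\bar A)^\Gamma$. For $\ell\neq p$, Tate's theorem over finite fields gives
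\[
\mathcal H\otimes\Q_\ell=\Hom_{M[G_K]}(V_\ell B,V_\ell A)=(M\otimes\Q_\ell)\psi_\ell .
\]
Hence $\mathcal H=M\bar g$ for an isogeny $\bar g$.

By \cite{Tate}, $\psi_p$ comes from a $\Gamma$-invariant quasi-isogeny of $p$-divisible groups over $\OO_{K'}$. By the $p$-adic form of Tate's theorem over finite fields \cite{WM}, its reduction lies in $\mathcal H\otimes\Q_p$. It therefore equals $a\bar g$ with $a\in(M\otimes\Q_p)^\times$. For large $n$, the map $p^na^{-1}\psi_p$ is a homomorphism of $p$-divisible groups lifting $p^n\bar g$. By the Serre--Tate theorem and Grothendieck's existence theorem, $p^n\bar g$ lifts to an isogeny $g$ over $\OO_{K'}$. This has the required form at $p$ by construction, and at $\ell\neq p$ by the displayed formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}(1) and (2)]
Let $\sigma$ be a section attached to $(y_v)$, with base point $\bar y\in Y(\Qbar)$. Let $\rho$ be the resulting action of $G_L$ on the Tate module of $\cA_{\bar y}$. For each embedding of $\Qbar$ over a place $v$, transport along some geometric path from $\bar y$ to $y_v$ identifies $\rho|_{G_{L_v}}$ with the Tate module of $\cA_{y_v}$. If there is a good embedding, Lemma~\ref{lem:global} provides $B$. Fix $M[G_L]$-isomorphisms $\chi_\ell:V_\ell B\to V_\ell\cA_{\bar y}$.

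Let $\iota$ be good, with corresponding transport $\tau_\iota$. By Proposition~\ref{prop:B}(2) and Lemma~\ref{lem:local}, there is an isogeny $g_\iota:B\to\cA_{y_w}$ over $\Qbar_p$ with $V_\ell g_\iota\in(M\otimes\Q_\ell)^\times\tau_\iota\chi_\ell$ for all $\ell$. If $y_w$ were not algebraic, the geometric generic fibre of $\cA$ would be isogenous to a variety defined over $\Qbar$. Its geometric monodromy would then be finite, contrary to Proposition~\ref{prop:B}(1). This proves (1), and it follows that $g_\iota$ descends to $\Qbar$.

If $\iota'$ is also good, then $g_{\iota'}g_\iota^{-1}$ agrees with $\tau_{\iota'}\tau_\iota^{-1}$ up to $(M\otimes\Q_\ell)^\times$ for every $\ell$. The latter is transport along a path in $Y_{\Qbar}$, which we may lift to a path in $s^{-1}(U_{\Qbar})$. The quadratic twist changes transport only by a sign. So Proposition~\ref{prop:B}(3) gives $s(y_\iota)^2=s(y_{\iota'})^2$. Taking $\iota'=\iota\gamma$ with $\gamma\in G_L$, so that $y_{\iota'}=\gamma^{-1}y_\iota$, shows that this number lies in $L$.
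\end{proof}

\subsection{The height bound}

The following search is modelled on that of \cite{AL}, with Lemma~\ref{lem:global} in place of the conjectures assumed there. We refer to \cite{AL} for routine computations with abelian varieties given by equations. The family $\cB$ is fixed once and for all. It is not isotrivial, so the comparison of heights in \cite{Fal} gives an absolute constant $c$ with
\begin{equation}\label{eq:height}
\operatorname{ht}(s_0)\le c\max\{1,h_{\mathrm{Fal}}(\cB_{s_0})\}\qquad\text{for all }s_0\in U(\Qbar),
\end{equation}
where $h_{\mathrm{Fal}}$ is the stable Faltings height. Equations for $\cB$ and an integer $c$ form part of the algorithm; we do not make them explicit.

\begin{proof}[Proof of Theorem~\ref{thm:key}(3)]
Compute $\cA$ and $S$, enlarging $S$ to contain $w$, and put $d=[M:\Q]$. By \cite[Satz 5]{Fal} (see \cite{Alp,AL}) we can compute a finite set $\Sigma$ of odd places outside $S$ with the following property: two $d$-dimensional abelian varieties over $L$ with good reduction outside $S$ are isogenous if their Frobenius traces agree on $\Sigma$.

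Let $S_n$ consist of $S$ and the places dividing $n!$. Let $R_n$ be the set of homomorphisms $G_L\to\GL_2(\OO_M/n!)$ which are unramified outside $S_n$ and, at each $v\in S_n$, are isomorphic to $\cA_y[n!]$ for some $y\in Y(L_v)$. For $v=w$ we also require $s(y)\in\Omega(L_w)$. By Hermite's theorem there are finitely many homomorphisms to consider. Each local condition asks for a local point on an explicit twisted cover of $Y$, and is decidable. So $R_n$ is finite and computable.

The $R_n$ form an inverse system. By compactness of $Y(L_v)$ and $\Omega(L_w)$, each element of the inverse limit satisfies the hypotheses of Lemma~\ref{lem:global}. It therefore comes from an abelian variety, which has good reduction outside $S$.

For $n$ beyond a computable bound, the $2$-primary part of an element of $R_n$ determines, by the Weil bounds, a vector of integral Frobenius traces on $\Sigma$. These vectors form a decreasing sequence of finite sets $T_n$. Every vector in $\bigcap T_n$ comes from the inverse limit, and hence from an abelian scheme over $\OO_{L,S}$. Now enumerate the projective $d$-dimensional abelian schemes over $\OO_{L,S}$, and stop once the first $n$ of them account for every vector in $T_n$. This happens eventually, since the $T_n$ stabilise.

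For any $(y_v)$ as in the theorem and any good $\iota$ over $w$, the variety $B$ in the proof of (1) is isogenous to a member of this finite list. Hence $\cB_{s(y_\iota)}$ is geometrically isogenous to a member of the list. It is defined over an extension of $L$ of degree at most $2$, by (2). All homomorphisms are defined after adjoining the $3$-torsion points, so the isogeny is defined over a field of bounded degree. The explicit isogeny estimate \cite[Th\'eor\`eme 1.4]{GR} now bounds $h_{\mathrm{Fal}}(\cB_{s(y_\iota)})$ in terms of that degree, $d$ and the heights of the listed varieties. We conclude by \eqref{eq:height}.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

Let $X$ be as in Theorem~\ref{thm:eff}, and let $(x_v)\in X(\A_\Q)^{\fcov}$ have section $\sigma$. After a cyclic permutation, $x_\infty$ lies over $I=I_1$. We use the notation of Section~\ref{sec:cover}, so that $p=p_1$.

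By Lemma~\ref{lem:etale}, $\sigma$ gives an action of $G_\Q$ on $N$. Its fixed field is the function field of a geometrically connected \'etale cover $Y\to X$ over $\Q$, with $\Qbar(Y)=N$. The section takes values in $\pi_1(Y)$, and so $(x_v)$ lifts to a point $(y_v)\in Y(\A_\Q)^{\fcov}$. By restricting the section, we see that this point also survives finite descent over every number field. For $s\in\Phi$, let $L_s$ be the compositum of $F$ with the field of definition of the function $s$ on $Y$.

\begin{lemma}\label{lem:fields}
Each $L_s$ is totally real. Every embedding $\iota:\Qbar\to\Qbar_p$ is good for at least one $s\in\Phi$. If $h=1$, it is good for all $s\in\Phi$.
\end{lemma}

\begin{proof}
Fix an embedding $\Qbar\to\Qbar_v$. The points $y\in Y(\Q_v)$ lying over the generic point of $Y$ are dense. Evaluation at such a point is a $G_{\Q_v}$-equivariant embedding $N\to\Qbar_v$, and it maps $\Phi$ onto the set of solutions $s$ of \eqref{eq:tower} at $x(y)$.

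Take $v=\infty$ and $y$ near $y_\infty$. By Lemma~\ref{lem:real}, complex conjugation acts trivially on $\Phi$. Then so do all of its conjugates in $G_\Q$, which proves the first claim.

Now take $v=p$. Since $\sqrt2\in\Q_p$, the completion of $L_s$ at $\iota$ is $\Q_p(s(y))$ for each such $y$. Apply Lemma~\ref{lem:padic} to a sequence of these points tending to $y_p$. The remaining claims follow, because $\Phi$ is finite and the sets $\Omega(K)$ are compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
Choose a connected finite \'etale Galois cover $X'\to X$ over $\Q$ with $N=\Qbar\cdot\Q(X')$. The curve $Y$ is determined by the homomorphism $G_\Q\to\Gal(X'/X)$ induced by $\sigma$. Locally this homomorphism comes from points of $X$, so it is unramified outside a computable set of primes. We can thus compute a finite list containing all possible $Y$.

For each $Y$ in the list, each $s\in\Phi$ with $L_s$ totally real, and each place $w\mid p$ of $L_s$, compute the bound of Theorem~\ref{thm:key}(3). Then find the finitely many points of $Y$ at which $s^2$ lies in $L_s$ and satisfies this bound. By Lemma~\ref{lem:fields} and Theorem~\ref{thm:key}, their images in $X$ include $x_p$. Doing this for all three arcs gives the required finite subscheme. It contains $X(\Q)$, since rational points survive descent.
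\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HP}]
Here $h=1$, so every embedding $\iota:\Qbar\to\Qbar_p$ is good for every $s\in\Phi$. By Theorem~\ref{thm:key}(1), $y_p=\iota(Q)$ for some $Q\in Y(\Qbar)$. Let $Q'=\gamma^{-1}Q$ with $\gamma\in G_\Q$. We must show that $Q$ and $Q'$ have the same image in $X$.

Apply Theorem~\ref{thm:key}(2) over $L_s$ to the embeddings $\iota$ and $\iota\gamma$. This gives $s(Q')^2=s(Q)^2$ for all $s\in\Phi$. Suppose that $s(Q')=-s(Q)$ for some $s$. Then $\tilde s=(1+s)/(1-s)\in\Phi$ satisfies $\tilde s(Q')=1/\tilde s(Q)$, so $\tilde s(Q)^4=1$. This contradicts goodness. Hence every $s\in\Phi$ takes the same value at $Q$ and $Q'$, and by \eqref{eq:tower} so do all the functions $r,q,u$.

The form $f$ has no zero in $\PP^1(\Q_p)$. So at $Q$ and $Q'$ the $z_j$ are finite and nonzero, with $z_j^2\ne D_j$. Both $-z_1/z_2$ and $-z_1z_2/D_2$ occur among the functions $u$. Therefore $(z_1,z_2)(Q')=\pm(z_1,z_2)(Q)$. By \eqref{eq:rel} and $b_1\ne b_2$, the sign is $+$. In particular $x(Q')=x(Q)$.

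It follows that $Q'=\delta(Q)$ for some $\delta\in\Gal(N/\Qbar(x))$. We have $z_j\circ\delta\in\{z_j,D_j/z_j\}$, and evaluating at $Q$ shows that $\delta$ fixes $z_j$. So $\delta$ fixes each $u$, and $q\circ\delta=\pm q$. By Lemma~\ref{lem:padic}(2), $q(Q)\notin\{0,\infty\}$, so $\delta$ fixes $q$. In the same way it fixes each $r$. Thus $\delta$ acts trivially on $N_0$, which contains $\Qbar(X)$ by Lemma~\ref{lem:sqrt}. Hence $Q$ and $Q'$ have the same image in $X$, and $x_p\in X(\Q)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alp} L.~Alp\"oge, {\it Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem{AL} L.~Alp\"oge and B.~Lawrence, {\it Conditional algorithmic Mordell}, arXiv:2408.11653.

\bibitem{AS} N.~Aoki and T.~Shioda, {\it Generators of the N\'eron--Severi group of a Fermat surface}, Arithmetic and Geometry I, Progr. Math. {\bf 35} (1983), 1--12.

\bibitem{BG} G.~Baldi and G.~Grossi, {\it Finite descent obstruction for Hilbert modular varieties}, arXiv:1910.12303.

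\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, {\it Potential automorphy and change of weight}, Ann. of Math. {\bf 179} (2014), 501--609.

\bibitem{BS} L.~A.~Betts and J.~Stix, {\it Galois sections and $p$-adic period mappings}, Ann. of Math. {\bf 201} (2025).

\bibitem{BT} F.~Bogomolov and Y.~Tschinkel, {\it Unramified correspondences}, Contemp. Math. {\bf 300} (2002), 17--25; {\it Couniformization of curves over number fields}, Progr. Math. {\bf 235}, 43--57.

\bibitem{Car} H.~Carayol, {\it Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986), 409--468.

\bibitem{CPV} B.~Creutz, J.~Pajwani and J.~F.~Voloch, {\it Galois invariants of finite abelian descent and Brauer sets}, arXiv preprint (2024).

\bibitem{CV} B.~Creutz and J.~F.~Voloch, {\it The Brauer--Manin obstruction for nonisotrivial curves over global function fields}, Algebra Number Theory {\bf 20} (2026).

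\bibitem{DM} P.~Deligne and G.~D.~Mostow, {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES {\bf 63} (1986), 5--89.

\bibitem{Fal} G.~Faltings, {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983), 349--366.

\bibitem{FW} G.~Faltings, G.~W\"ustholz et al., {\it Rational Points}, Aspects of Mathematics E6, Vieweg (1984).

\bibitem{GR} \'E.~Gaudron and G.~R\'emond, {\it Polarisations et isog\'enies}, Duke Math. J. {\bf 163} (2014), 2057--2108.

\bibitem{HS} D.~Harari and J.~Stix, {\it Descent obstruction and fundamental exact sequence}, arXiv:1005.1302.

\bibitem{HV} D.~Helm and J.~F.~Voloch, {\it Finite descent obstruction on curves and modularity}, Bull. Lond. Math. Soc. {\bf 43} (2011), 805--810.

\bibitem{OAI} OpenAI, {\it The $p$-adic section conjecture}, preprint (September 2026), github.com/openai/math.

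\bibitem{Pat} S.~Patrikis, {\it Variations on a theorem of Tate}, Mem. Amer. Math. Soc. {\bf 258} (2019).

\bibitem{PVZ} S.~Patrikis, J.~F.~Voloch and Y.~Zarhin, {\it Anabelian geometry and descent obstructions on moduli spaces}, Algebra Number Theory {\bf 10} (2016), 1191--1219.

\bibitem{Rib} K.~Ribet, {\it Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. {\bf 98} (1976), 751--804.

\bibitem{Stoll} M.~Stoll, {\it Finite descent obstructions and rational points on curves}, Algebra Number Theory {\bf 1} (2007), 349--391.

\bibitem{Tate} J.~Tate, {\it $p$-divisible groups}, Proceedings of a Conference on Local Fields, Springer (1967), 158--183.

\bibitem{WM} W.~Waterhouse and J.~S.~Milne, {\it Abelian varieties over finite fields}, Proc. Sympos. Pure Math. {\bf 20} (1971), 53--64.

\end{thebibliography}
\end{document}
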